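\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\gh}{\hat g}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\LT}{L{\mathcal T}}

\begin{document}

\title{Large data existence for the Einstein vacuum equations\\
in damped wave coordinates}
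\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We add two explicit damping terms to the wave coordinate condition and prove
that they suppress coordinate singularities for arbitrary smooth initial
data. The reduced Einstein equations remain a system of quasilinear wave
equations. If the two damping constants are large enough, the solution covers
any prescribed compact part of the future maximal development by space-like
slices. No smallness, symmetry or absence of caustics is assumed. For closed
or asymptotically Euclidean data, and with damping that depends on time alone,
every future complete development is a global solution of the reduced
equations.

\vskip .4pc\noindent
A Cole--Hopf transformation turns the equation for the time coordinate into
the Klein--Gordon equation with imaginary mass. The main step is to show that
the logarithm of its solution has a time-like gradient, also beyond the cut
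locus of the initial slice, and that after normalization it converges to the
Lorentzian distance from that slice.
\end{abstract}

\section{Introduction}
This paper is concerned with the lifespan of hyperbolic gauges for the
Einstein vacuum equations
$$
R_{\mu\nu}=0
$$
in $3+1$ dimensions, when the data are large. An initial data set consists of
a connected 3-manifold $\Si$, a Riemannian metric $g_0$ and a symmetric
two-tensor $k_0$, subject to the constraint equations. Choquet-Bruhat
\cite{CB} solved the local Cauchy problem by requiring the coordinates to
satisfy $\Box_g x^\mu=0$. In such {\it wave coordinates} the equations become
\begin{equation}\label{eq:undamped}
g^{\alpha\beta}\pa_\alpha\pa_\beta g_{\mu\nu}={\mathcal N}_{\mu\nu}(g,\pa g).
\end{equation}
Choquet-Bruhat and Geroch \cite{CB-G} assembled the local solutions into the
maximal globally hyperbolic development $(M,g)$. This is an abstract manifold,
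whereas a solution of \eqref{eq:undamped} lasts only as long as its
coordinates do. A blow up for \eqref{eq:undamped} may therefore have no
geometric meaning.

Near Minkowski space this does not happen. Lindblad and Rodnianski
\cite{L-R1}, \cite{L-R2} proved that \eqref{eq:undamped} has global solutions
for small data, and so recovered the stability theorem of Christodoulou and
Klainerman \cite{C-K} in a gauge that had been thought unsuitable for it. The
small data theory now extends to very slow decay and to other gauges, see
\cite{Sh}, \cite{St}, \cite{L-O-W}. Luk and Oh \cite{L-O} proved stability of
large dispersive solutions, which are assumed to be given in suitable global
coordinates.

For general data wave coordinates do break down, even in flat space-time.
Alcubierre \cite{Al} and Alcubierre and Mass\'o \cite{A-M} found coordinate
singularities for a range of hyperbolic slicing conditions, and Hern
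\cite{He} studied them in cosmological models. Friedrich \cite{Fr} observed
that hyperbolicity is retained under the more general condition
$\Box_g x^\mu=-F^\mu$, with arbitrary {\it gauge source functions} $F^\mu$.
Every coordinate system satisfies such a condition, but to write down its
source functions one has to know the solution. The problem of choosing a gauge
in advance, so that it lasts as long as the space-time, is discussed by
Friedrich and Rendall \cite{F-R}. Source functions that produce damping were
used by Ringstr\"om \cite{Ri} near solutions with accelerated expansion.
Damped wave gauges were introduced in numerical relativity by Lindblom and
Szil\'agyi \cite{L-S} and by Choptuik and Pretorius \cite{C-P}, and they work
well in simulations of black hole collisions. We know of no earlier theorem
that controls the lifespan of an explicit hyperbolic gauge, beyond local
existence, for arbitrary data.

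In this paper we prove such a theorem for the {\it damped wave coordinates}
$(t,x)$ defined by
\begin{align}
&\Box_g t+\la\big(1+g(\nab t,\nab t)\big)=0,\label{eq:time}\\
&\Box_g x+\ka\, dx(\nab t)=0.\label{eq:space}
\end{align}
The signature is $(-,+,+,+)$ and $\la,\ka\ge 0$ are the damping coefficients.
If $\Si=\R^3$ one may take $x=(x^1,x^2,x^3)$ to be three scalar functions. In
general $x$ is a map into $\Si$, and $\Box_g x$ is its tension field with
respect to a fixed Riemannian metric $\gh$. Condition \eqref{eq:space} agrees
with the spatial condition of \cite{L-S} up to a factor of the lapse. In
\eqref{eq:time} the logarithmic term of \cite{L-S} is replaced by a quadratic
one. The reduced equations differ from \eqref{eq:undamped} by lower order
terms only. We show that any compact part of the future of $\Si$ is covered by
these coordinates once $\la$, and then $\ka$, are large enough. The solution
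thus enters the choice of gauge only through lower bounds for two numbers.

The intuition comes from dividing \eqref{eq:time} by $\la$. The formal limit
is the eikonal equation $g(\nab t,\nab t)=-1$ of Gaussian coordinates, which
fail at the first caustic, and $\la^{-1}\Box_g t$ plays the role of a
viscosity. The substitution $\phi=e^{\la t}$, modelled on that of Hopf
\cite{Ho} and Cole \cite{Co}, gives the linear equation
\begin{equation}\label{eq:KG}
\Box_g\phi+\la^2\phi=0.
\end{equation}
Its solution is smooth on all of $M$, and the question is whether it is
positive with a time-like gradient. In Varadhan's Riemannian theory \cite{Va}
of the operator $\Delta-\la^2$, positivity follows from the maximum principle.
No such principle is available here, since the retarded fundamental solution
of a curved space-time is in general not a positive measure beyond conjugate
points. We prove that a maximum principle nevertheless holds at the scale
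$\la^{-1}$, with an error small enough to allow a gradient estimate.

The results concern the gauge. They do not decide which data lead to a
singular space-time, and in a singular space-time they cover only compact
parts. The required damping depends on the solution, and we show in the last
section that no fixed value of $\la$ serves for all data.

\section{The main results and the strategy of the proof}
All data are smooth. We write $M^+=J^+(\Si)$, denote by $n$ the future unit
normal of $\Si$, and impose the initial conditions
\begin{equation}\label{eq:gaugedata}
t=0,\qquad nt=1,\qquad x=\mathrm{id},\qquad dx(n)=0\qquad\text{on }\Si.
\end{equation}
Let $\tau(p)$ be the supremum of the lengths of causal curves from $\Si$ to
$p\in M^+$. This function is continuous, and the supremum is attained by a
geodesic normal to $\Si$, see \cite[Chapter 14]{ON}. The reduced Einstein
equations \eqref{eq:reduced} and their data \eqref{eq:reddata} are written out
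in the next section. Our first result has no hypothesis on the data.

\begin{theorem}\label{th:compact}
Let $(\Si,g_0,k_0)$ be any vacuum initial data set, let $\gh$ be any
Riemannian metric on $\Si$, let $K\subset M^+$ be compact and let $\ve>0$.
There is a $\la_0$, and for each $\la\ge\la_0$ there is a $\ka_0$, such that
the following holds for all constants $\la\ge\la_0$, $\ka\ge\ka_0$.

The solution $(t,x)$ of \eqref{eq:time}, \eqref{eq:space},
\eqref{eq:gaugedata} exists on a neighborhood of $J^-(K)\cap M^+$ in $M^+$,
and maps it diffeomorphically onto an open subset of $[0,\infty)\times\Si$.
In these coordinates $g$ is a smooth solution of the reduced Einstein
equations. On this neighborhood $dt$ stays in a compact set of time-like
covectors independent of $\la$, and
\begin{equation}\label{eq:mainest}
g(\nab t,\nab t)\le -1+\ve,\qquad |t-\tau|\le\ve .
\end{equation}
\end{theorem}

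\begin{remark}
The assertions about $(t,x)$ do not use the field equations. They hold in
every smooth globally hyperbolic space-time of dimension $3+1$, and so also in
the presence of matter or of a cosmological constant.
\end{remark}

We call the data {\it asymptotically Euclidean} if the complement of a compact
subset of $\Si$ is a finite union of exteriors of balls in $\R^3$, on which
$(g_0)_{ij}-\delta_{ij}$ and $k_0$ tend to zero with all their derivatives. No
rate is required. We then take $\gh$ to be Euclidean on the ends.

\begin{theorem}\label{th:complete}
Assume that $\Si$ is closed or that the data are asymptotically Euclidean.

1) Let $T<T'$, and suppose that all future directed geodesics normal to $\Si$
extend to proper time $T'$. Then for all constants $\la\ge\la_0$,
$\ka\ge\ka_0(\la)$ the reduced Einstein equations have a smooth solution on
$[0,T]\times\Si$.

2) Suppose that $M$ is future time-like geodesically complete and let $\ve>0$.
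There are smooth nondecreasing functions $\la(t)$, $\ka(t)$ for which the
reduced Einstein equations have a global smooth solution on
$[0,\infty)\times\Si$. This solution is isometric to all of $M^+$, and
$|t-\tau|\le\ve$.

In both cases the level sets of $t$ are space-like Cauchy hypersurfaces.
\end{theorem}

By the first part, a blow up in bounded time that persists under strong
damping implies geodesic incompleteness. In the second part $\la$ and $\ka$
are constant except on short intervals following the integer times, and each
new value may be any number above a threshold.

If the space-time disperses, then a single constant $\la$ suffices for all
time. In coordinates $(s,y)\in[0,\infty)\times\R^3$ let $m$ be the Minkowski
metric, $q=|y|-s$ and $L=\pa_s+\pa_{|y|}$. As in \cite{L-R1}, $|h|_{\LT}$
denotes the size of the components $h_{LL}$ and $h_{LA}$, with $A$ a unit
vector tangent to the spheres. The size of the same components of the tensors
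$\pa_\alpha h$ is denoted by $|\pa h|_{\LT}$.

\begin{theorem}\label{th:disp}
Suppose that $M^+=[0,\infty)\times\R^3$ with $g=m+h$ and $g^{00}\le-c<0$.
Suppose that $g$ and $g^{-1}$ are bounded with ten derivatives, and with all
derivatives on bounded intervals of $s$. Assume that for some
$0<\gamma\le1/2$, and some $C$ of arbitrary size,
\begin{equation}\label{eq:disp}
\begin{aligned}
&|h|\le \frac{C}{(1+s)^{\gamma}},&&
\sum_{k=1}^3|\pa^k h|\le \frac{C}{(1+s)^{1/2+\gamma}(1+|q|)^{1/2+\gamma}},\\
&|h|_{\LT}\le C\,\frac{1+|q|}{1+s},\qquad&&
|\pa h|_{\LT}\le \frac{C}{(1+s)^{1+\gamma}}.
\end{aligned}
\end{equation}
Then for every sufficiently large constant $\la$ the solution $t$ of
\eqref{eq:time}, \eqref{eq:gaugedata} exists on all of $M^+$. It is comparable
to $s$, its level sets are space-like Cauchy hypersurfaces, and its lapse lies
between two positive constants. With this $\la$ and a suitable function
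$\ka(t)$ the reduced Einstein equations have a global smooth solution
isometric to $M^+$.
\end{theorem}

The solutions of \cite{L-R1} satisfy \eqref{eq:disp} with a small $C$, see
Theorem 14.1 there. We next describe the main steps of the proof.

{\bf The continuity argument.} We solve \eqref{eq:KG} and set
$t=\la^{-1}\log\phi$. For a suitable time-like vector field $X$, and constants
$\beta<1$ and $R$ independent of $\la$, we assume that
\begin{equation}\label{eq:boot}
\phi>0,\qquad g(\nab t,\nab t)\le-\beta^2,\qquad 0<Xt\le R
\end{equation}
in the causal past of a point $p$. We then show that all of these inequalities
are strict at $p$.

{\bf The higher derivatives.} Under \eqref{eq:boot} the function $\phi$ decays
exponentially, at a rate proportional to $\la$, along every past directed
causal curve. Very high frequencies propagate like free waves and cannot keep
up with the growth of $\phi$. The standard energy estimate turns this into the
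bounds $|\nab^k\phi|\le C\la^k\phi$.

{\bf The limit at the scale $\la^{-1}$.} We can now rescale at $p$ and obtain a
positive solution of $\Box_m\Phi+\Phi=0$ in a past cone of Minkowski space. By
an argument of Choquet--Deny type \cite{De} it is an average of exponentials
$e^{\xi\cdot z}$ with unit time-like $\xi$. An average of such covectors has
Lorentzian length at least one, and this improves the second inequality in
\eqref{eq:boot}.

{\bf The gradient estimate.} The last inequality has to be propagated through
a number of steps of order $\la$, so a compactness argument is not enough.
Following Bernstein's method, we choose $X$ so that $\psi=\la\phi(R-Xt)$ is a
supersolution, with a relative margin of order $\la^{-1}$. In normal
coordinates the metric at the scale $\la^{-1}$ is flat up to $O(\la^{-2})$.
The positivity of the flat Kirchhoff kernel then gives $\psi(p)>0$. This is
where we use that there are three space dimensions.

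{\bf The spatial coordinates.} Once $t$ is known, the flow of $\nab t$ provides
regular spatial coordinates. The solution of \eqref{eq:space} converges to
them as $\ka\to\infty$.

\section{The Einstein equations in damped wave coordinates}
Let $D$ be the connection of the metric $-dt^2+\gh$ on $\R\times\Si$, with
Christoffel symbols $\hat\Gamma^\mu_{\alpha\beta}$. For a Lorentzian metric
$g$ define the vector fields $\Gamma$ and $F$ by
$$
\Gamma^\mu=g^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}
-\hat\Gamma^\mu_{\alpha\beta}\big),\qquad
F^0=\la\,(1+g^{00}),\qquad F^i=\ka\, g^{0i}.
$$
Here $\la$ and $\ka$ may depend on $t$. We use the standard identity, see
\cite{F-R},
\begin{equation}\label{eq:ricci}
2R_{\mu\nu}=-g^{\alpha\beta}D_\alpha D_\beta g_{\mu\nu}
+({\mathcal L}_\Gamma g)_{\mu\nu}+{\mathcal N}_{\mu\nu}(g,Dg).
\end{equation}
The term ${\mathcal N}$ is a quadratic form in $Dg$ plus a term linear in the
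curvature of $\gh$. The {\it reduced Einstein equations} are
\begin{equation}\label{eq:reduced}
g^{\alpha\beta}D_\alpha D_\beta g_{\mu\nu}
={\mathcal N}_{\mu\nu}(g,Dg)+({\mathcal L}_F g)_{\mu\nu}.
\end{equation}
Since $F$ contains no derivatives of $g$, this is a system of quasilinear wave
equations. Its data at $t=0$ are
\begin{equation}\label{eq:reddata}
g=-dt^2+g_0,\qquad \pa_t g_{ij}=-2(k_0)_{ij},\qquad \Gamma=0.
\end{equation}
The last condition determines $\pa_t g_{0\mu}$. The data do not depend on
$\la$ or $\ka$.

\begin{lemma}\label{le:reduce}
Suppose that a solution $(t,x)$ of \eqref{eq:time}, \eqref{eq:space},
\eqref{eq:gaugedata} maps an open subset of $M^+$ diffeomorphically onto an
open subset of $[0,\infty)\times\Si$. Then the image of $g$ solves
\eqref{eq:reduced}, \eqref{eq:reddata}.
\end{lemma}
\begin{proof}
The tension field of the identity map from $g$ to $-dt^2+\gh$ is $-\Gamma$.
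Hence \eqref{eq:time} and \eqref{eq:space} say that $\Gamma=F$, and
\eqref{eq:reduced} follows from \eqref{eq:ricci}. By \eqref{eq:gaugedata} we
have $g^{00}=-1$ and $g^{0i}=0$ on $\Si$. So $F$ vanishes there, and
\eqref{eq:reddata} follows.
\end{proof}

It therefore suffices to study the gauge equations on the fixed space-time
$M$. To be able to restart the construction we allow the more general data
\begin{equation}\label{eq:gendata}
t=0,\qquad nt=a>0,\qquad x=\mathrm{id},\qquad dx(n)=V\qquad\text{on }\Si.
\end{equation}
For constant $\la>0$ we have
$\Box_g e^{\la t}=\la e^{\la t}\big(\Box_g t+\la g(\nab t,\nab t)\big)$. Thus
$t$ solves \eqref{eq:time} with these data exactly when $\phi=e^{\la t}$
solves
\begin{equation}\label{eq:phi}
\Box_g\phi+\la^2\phi=0,\qquad \phi|_\Si=1,\qquad n\phi|_\Si=\la a.
\end{equation}

\section{Regular slabs}
We shall work in regions of bounded geometry.

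\begin{defi}
Let $W=I\times\Si$, where $I=[0,S]$ or $I=[0,\infty)$. Let $s$ be the
projection onto $I$, and let $g$ be a Lorentzian metric on $W$. We call $W$ a
{\it regular slab} if for each $(\sigma,y)\in W$ there is a chart of $\Si$
centered at $y$, with range the unit ball $B$, such that on
$(I\cap[\sigma-1,\sigma+1])\times B$ we have $g^{00}\le -c<0$, and the
components of $g$ and $g^{-1}$ are bounded with all their derivatives. The
constant $c$ and the bounds up to order ten are to be uniform in $(\sigma,y)$.
The other bounds are to be uniform when $\sigma$ is bounded. If $I=[0,S]$ the
slab is {\it finite}, and $\{s=S\}$ is its {\it top}.
\end{defi}

The future is the direction of increasing $s$. We identify $\Si$ with
$\{s=0\}$, extend $n$ as the future unit normal of the level sets of $s$, and
measure tensors with the Riemannian metric $g_{\alpha\beta}+2n_\alpha n_\beta$.
We write $C_b^\infty$ for the class of tensors that are bounded with all their
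derivatives. On a regular slab we always assume that $\gh$, $\gh^{-1}$, $a$,
$a^{-1}$ and $V$ are in $C_b^\infty$ in the charts at $\sigma=0$. In particular
$(\Si,\gh)$ has bounded geometry.

The notation $A\les B$ means $A\le CB$. Unless $\la$ has been fixed, the
constants $c,C>0$ are independent of $\la$ and of the point considered.

The Riemannian length of a causal curve is comparable to the increment of $s$
along it. Consequently the level sets of $s$ are Cauchy hypersurfaces,
$s\les\tau\les s$, and the causal past $W_p$ of a point $p$ in $W$ is compact.
Moreover,
\begin{equation}\label{eq:volume}
\operatorname{vol}\big(W_p\cap\{s=s(p)-h\}\big)\les h^3e^{Ch}.
\end{equation}
Indeed, for small $h$ this set lies in a ball of radius $Ch$. The number of
coordinate balls needed to cover it grows by a bounded factor in each further
time step of fixed small size.

There is a $\tau_0>0$ such that Gaussian coordinates identify
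$\{\tau\le\tau_0\}$ with $[0,\tau_0]\times\Si$, with a metric in $C_b^\infty$.
We fix $\delta>0$ such that this set contains $\{s\le2\delta\}$.

\begin{defi}
A regular slab is {\it admissible} if there are a future directed vector field
$X$, a positive function $w$ and a number $\gamma>0$ such that
\begin{align}
&|X|\les1,\qquad g(X,X)\le-c,\qquad
(1+s)^{-2}\les w\les(1+s)^{-\gamma},\label{eq:adm1}\\
&|\nab w|+|\nab X|+|\nab^2X|+|\Rm|+|\nab\Rm|\les w,\label{eq:adm2}
\end{align}
and such that for every $\rho$ there is a $c_\rho>0$ with
\begin{equation}\label{eq:adm3}
g(\nab_uX,u)\ge c_\rho\, w\qquad\text{whenever}\quad g(u,u)=-1,\quad|u|\le\rho.
\end{equation}
\end{defi}

Here $\Rm$ is the curvature tensor. Condition \eqref{eq:adm3} says that the
energy $-g(X,u)$ of a freely falling particle decreases, at a rate that
dominates the curvature.

\begin{lemma}\label{le:finite}
Every finite regular slab is admissible.
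\end{lemma}
\begin{proof}
Take $w=1$ and $X=e^{-As}n$. For future directed causal $u$,
$$
g(\nab_uX,u)=e^{-As}\big(A\,ds(u)\,|g(n,u)|+g(\nab_un,u)\big)
\ge e^{-As}(cA-C)|u|^2.
$$
It remains to choose $A$ large.
\end{proof}

\section{Energy estimates for the damped wave equation}
The next lemma will be used both for the time function near $\Si$ and for the
spatial coordinates. We write $\pa\zeta$ for $(\pa_t\zeta,D_i\zeta)$.

\begin{lemma}\label{le:damped}
Let $(\Si,\gh)$ have bounded geometry and let $T<\infty$. Consider the problem
\begin{equation}\label{eq:damped}
\pa_t^2\zeta+\ka\,\pa_t\zeta-A^{ij}D_iD_j\zeta=G(t,y,\zeta,\pa\zeta),
\qquad \zeta=\pa_t\zeta=0\quad\text{at }t=0,
\end{equation}
for a time dependent function or vector field $\zeta$ on $\Si$. Assume that
$A\in C_b^\infty$ is uniformly positive definite, and that $G$ is in
$C_b^\infty$ on the set $|\zeta|+|\pa\zeta|\le\eta$. The function $G$ may
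depend on $\ka$, provided that $\eta$ and the bounds for $G$ and for its
derivatives in $(y,\zeta,\pa\zeta)$ do not. Then for large $\ka$ there is a
solution in $C_b^\infty([0,T]\times\Si)$, and
$|\zeta|+|\pa\zeta|\le C\ka^{-1/2}$ with $C$ independent of $\ka$.
\end{lemma}
\begin{proof}
The problem is locally well posed in uniformly local Sobolev spaces, and
regularity persists as long as $|\zeta|+|\pa\zeta|\le\eta/2$, see \cite{Ka}.
For $y_0\in\Si$ let $\omega=\exp(-C_0\operatorname{dist}(\cdot,y_0))$, where
$C_0$ is so large that $\int\omega\les1$. Set
$$
P=\sum_{k\le3}\int\omega\,|D^k\pa_t\zeta|^2,\qquad
E=P+\int\omega\Big(|\zeta|^2
+\sum_{k\le3}A^{ij}D_iD^k\zeta\cdot D_jD^k\zeta\Big),
$$
where $D^k$ denotes spatial derivatives. Suppose that $\sup_{y_0}E$ is below a
small fixed constant. The Sobolev inequality then gives
$|\zeta|+|\pa\zeta|\le\eta/2$, and the right hand side of \eqref{eq:damped} is
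bounded in $H^3$ on each unit ball.

We apply $D^k$ to the equation and multiply by $\omega D^k\pa_t\zeta$. The
damping term commutes with $D^k$, and $|D\omega|\les\omega$. Hence
$$
\frac{dE}{dt}+2\ka P\le CE+CP^{1/2}\le CE+\ka P+\frac{C}{\ka}.
$$
Gronwall's inequality gives $E\les\ka^{-1}$, uniformly in $y_0$. For large
$\ka$ this improves the assumed bound, and the lemma follows.
\end{proof}

\begin{lemma}\label{le:collar}
Let $\phi$ solve \eqref{eq:phi} on a regular slab. For large $\la$ it is
positive on $\{s\le2\delta\}$, and there $t=\la^{-1}\log\phi$ satisfies
$$
t=\tau+O(\la^{-1}),\qquad dt=\vartheta\,d\tau+O(\la^{-1}),\qquad
\min(1,\inf a)\le\vartheta\le\max(1,\sup a).
$$
\end{lemma}
\begin{proof}
In Gaussian coordinates $g=-d\tau^2+g_\tau$ and
$\Box_g=-\pa_\tau^2-\theta\pa_\tau+\Delta_{g_\tau}$, where
$\theta=\pa_\tau\log\sqrt{\det g_\tau}$. Let $b=(\det g_\tau/\det g_0)^{-1/4}$,
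so that $2\pa_\tau b+\theta b=0$, and write $\phi=e^{\la\tau}bv$. Then
$$
\pa_\tau^2v+2\la\pa_\tau v=b^{-1}\Delta_{g_\tau}(bv)
-b^{-1}\big(\pa_\tau^2b+\theta\pa_\tau b\big)v.
$$
At $\tau=0$ we have $v=1$ and $\pa_\tau v=\la(a_\la-1)$, where
$a_\la=a+\theta|_\Si/(2\la)$. The function
$$
v_0=e^{-\la\tau}\big(\cosh\la\tau+a_\la\sinh\la\tau\big)
$$
has the same data and is annihilated by the left hand side. It is bounded
below by a positive constant, and it is bounded with all spatial derivatives,
uniformly in $\la$. Lemma \ref{le:damped}, with $\ka=2\la$, shows that $v-v_0$
and its first derivatives are $O(\la^{-1/2})$. Now
$t=\tau+\la^{-1}\log(bv)$, and the quantity
$$
1+\frac{\pa_\tau v_0}{\la v_0}
=\frac{\sinh\la\tau+a_\la\cosh\la\tau}{\cosh\la\tau+a_\la\sinh\la\tau}
$$
lies between $1$ and $a_\la$. This proves the lemma.
\end{proof}

\section{Positive solutions in Minkowski space}
Let $\cC=\{z=(z^0,z')\in\R^{1+3}:\,z^0\le-|z'|\}$ be the closed past cone. On
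its boundary, parametrized by $z'$, let $d\mu=dz'/(4\pi|z'|)$. If
$\Psi\in C^2(\cC)$, and $\Psi$, $\pa\Psi$ and $\Box_m\Psi$ decay exponentially,
then Kirchhoff's formula reads
\begin{equation}\label{eq:kirchhoff}
\Psi(0)=\int(-\Box_m\Psi)\,d\mu.
\end{equation}
For $0<\beta<1<R_1$ we introduce the sets of covectors
\begin{equation}\label{eq:K}
\cK=\big\{\xi:\ (\beta^2+|\xi'|^2)^{1/2}\le\xi_0\le R_1\big\},\qquad
\cH=\big\{\xi\in\cK:\ \xi_0^2-|\xi'|^2=1\big\}.
\end{equation}
The set $\cK$ is compact and convex, and $\xi\cdot z\le-c|z|$ for $\xi\in\cK$
and $z\in\cC$. The following is a version of Deny's theorem \cite{De} for the
semigroup $\cC$. We include the classical extreme point argument.

\begin{lemma}\label{le:deny}
Let $\Phi\in C^2(\cC)$ be positive, with $\Phi(0)=1$, $\Box_m\Phi+\Phi=0$ and
$d\Phi/\Phi\in\cK$. Then there is a probability measure $\nu$ on $\cH$ such
that
\begin{equation}\label{eq:laplace}
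\Phi(z)=\int_{\cH}e^{\xi\cdot z}\,d\nu(\xi).
\end{equation}
\end{lemma}
\begin{proof}
Let $\cP$ be the set of positive, locally Lipschitz functions $\Psi$ on $\cC$
such that $\Psi(0)=1$, $d\Psi/\Psi\in\cK$ almost everywhere, and
\begin{equation}\label{eq:conv}
\Psi(z)=\int\Psi(z+z_1)\,d\mu(z_1),\qquad z\in\cC.
\end{equation}
The first two conditions imply $e^{-C|z|}\le\Psi\le e^{-c|z|}$. By
\eqref{eq:kirchhoff} we have $\Phi\in\cP$.

The set $\cP$ is convex because $\cK$ is. The condition on the gradient is
equivalent to
$$
\log\Psi(z)-\log\Psi(z_1)\le\max_{\xi\in\cK}\,\xi\cdot(z-z_1),
\qquad z,z_1\in\cC.
$$
By the Arzel\`a--Ascoli theorem and dominated convergence, $\cP$ is therefore
compact for locally uniform convergence.

Let $\Psi$ be an extreme point of $\cP$. The functions
$\Psi(\cdot+z_1)/\Psi(z_1)$ belong to $\cP$. By \eqref{eq:conv}, $\Psi$ is
their barycenter with respect to the probability measure $\Psi(z_1)d\mu(z_1)$.
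An extreme point is represented only by the Dirac mass, see \cite{Ph}. Hence
$\Psi(z+z_1)=\Psi(z)\Psi(z_1)$ for almost every $z_1\in\pa\cC$, and by
continuity for every such $z_1$. Each vector in $\cC$ is a sum of two vectors
in $\pa\cC$, so $\log\Psi$ is additive on $\cC$. It follows that
$\Psi=e^{\xi\cdot z}$ with $\xi\in\cK$. Comparing \eqref{eq:kirchhoff} with
\eqref{eq:conv} gives $\xi\in\cH$. Choquet's theorem \cite{Ph} now yields
\eqref{eq:laplace}.
\end{proof}

\section{Estimates for the time function on a curved space time}
This section contains the main estimate of the paper.

\begin{theorem}\label{th:time}
Let $W$ be an admissible slab and let $\phi$ solve \eqref{eq:phi}. For large
$\la$ the function $\phi$ is positive on $W$, and $t=\la^{-1}\log\phi$
satisfies
\begin{equation}\label{eq:temporal}
nt>0,\qquad |dt|\le C,\qquad g(\nab t,\nab t)\le-c,
\end{equation}
with $c,C>0$ independent of $\la$. Given $\ve>0$, for large $\la$ we also have
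$|t-\tau|\le\ve(1+\tau)$. If $a=1$, then in addition
$g(\nab t,\nab t)\le-1+\ve$.
\end{theorem}

We fix the constants
$$
\beta=\tfrac12\min(1,\inf a),\qquad
R=2\max(1,\sup a)\,\sup_{s\le2\delta}X\tau,
$$
and call a point $p$ {\it good} if \eqref{eq:boot} holds on $W_p$. Points in
the past of a good point are good. By Lemma \ref{le:collar}, for large $\la$
all inequalities in \eqref{eq:boot} are strict on $\{s\le2\delta\}$.

Since $X$ is bounded and uniformly time-like, there is an $R_1$ with the
following property. At a good point, in any orthonormal frame with $e_0=n$,
the covector $dt$ belongs to the set $\cK$ of \eqref{eq:K}. Hence $dt/ds$ lies
between two positive constants along causal curves that end at a good point
$p$, and
\begin{equation}\label{eq:growth}
e^{-C\la(s(p)-s)}\le\frac{\phi}{\phi(p)}\le e^{-c\la(s(p)-s)}
\qquad\text{on }W_p.
\end{equation}

\subsection{The higher derivatives}
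\begin{lemma}\label{le:deriv}
For large $\la$, at every good point $p$ with $s(p)\ge\delta/2$,
\begin{equation}\label{eq:deriv}
|\nab^k\phi(p)|\les\la^k\phi(p),\qquad k\le3.
\end{equation}
\end{lemma}
\begin{proof}
For $0\le\sigma\le s(p)$ let
$$
E_k(\sigma)=\sum_{j\le k}\|\nab^j\phi\|_{L^2(W_p\cap\{s=\sigma\})}.
$$
With $c$ as in \eqref{eq:growth}, we claim that
\begin{equation}\label{eq:Ek}
E_k(\sigma)\les\la^{k-3/2}\,\phi(p)\,e^{-c\la(s(p)-\sigma)/2},\qquad k\le6.
\end{equation}
For $k=0$ this follows from \eqref{eq:growth} and \eqref{eq:volume}.

Commuting derivatives through the equation we obtain
$$
|\Box_g\nab^j\phi|\les\la^2|\nab^j\phi|+\sum_{i\le j}|\nab^i\phi|.
$$
We apply the energy inequality with the multiplier $n$ to the tensors
$\nab^j\phi$, $j\le k$, on $W_p$. The lateral boundary of $W_p$ is an achronal
Lipschitz hypersurface, see \cite[Proposition 6.3.1]{H-E}, so the flux through
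it has the favorable sign. This gives
$$
E_{k+1}(\sigma)\les E_0(\sigma)+e^{C\sigma}E_{k+1}(0)
+\la^2\int_0^\sigma e^{C(\sigma-\sigma')}E_k(\sigma')\,d\sigma'.
$$
On $\Si$ we have $\phi=1$ and $|\nab^j\phi|\les\la^j$, so
$E_{k+1}(0)\les\la^{k+1}E_0(0)$. If $c\la\ge4C$, the exponential in
\eqref{eq:Ek} absorbs the factors $e^{C\sigma}$ and $e^{C(\sigma-\sigma')}$,
and the integration gains a factor $\la^{-1}$. This proves \eqref{eq:Ek} by
induction.

Integrating in $\sigma$ gives
$\|\nab^k\phi\|_{L^2(W_p)}\les\la^{k-2}\phi(p)$ for $k\le6$. In a chart, $W_p$
contains a cone with vertex $p$, fixed aperture and height $\la^{-1}$. We
rescale this cone to unit size and use the Sobolev embedding
$H^3\subset L^\infty$ to obtain \eqref{eq:deriv}.
\end{proof}

\subsection{The limit at the scale $\la^{-1}$}
Normal coordinates at $p$ will always refer to an orthonormal frame with
$e_0=n$.

\begin{lemma}\label{le:limit}
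Let $\la_j\to\infty$, and let $\phi_j$ be the corresponding solutions of
\eqref{eq:phi}. Let $p_j$ be good for $\phi_j$, with $s(p_j)\ge\delta$. Then a
subsequence of the functions
$$
\Phi_j(z)=\phi_j\big(\exp_{p_j}(z/\la_j)\big)/\phi_j(p_j)
$$
converges in $C^2$, on compact subsets of $\cC$, to a function of the form
\eqref{eq:laplace}.
\end{lemma}
\begin{proof}
If $z$ lies in a compact subset of $\cC$ and $j$ is large, then
$\exp_{p_j}(z/\la_j)$ is a good point with $s\ge\delta/2$. By
\eqref{eq:growth} and \eqref{eq:deriv} the $\Phi_j$ are locally bounded in
$C^3$ and locally bounded away from zero. The rescaled metrics converge in
$C^1$ to $m$, and the rescaled normal $n$ converges to $e_0$. Every limit
therefore satisfies the hypotheses of Lemma \ref{le:deny}.
\end{proof}

\begin{cor}\label{cor:limit}
There is a $c_1>0$, and for every $\ve>0$ there is an $\ell>0$, such that for
large $\la$ the following holds at every good point $p$ with $s(p)\ge\delta$:
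\begin{align}
&g(\nab t,\nab t)\le-1+\ve,\label{eq:steep}\\
&(\Box_g+\la^2)X\phi\ge c_1\la^2w\,\phi,\label{eq:sub}
\end{align}
and there is a future directed unit vector $u$ at $p$, with $|u|\le2R_1$, such
that
\begin{equation}\label{eq:step}
t(p)-t\big(\exp_p(-\ell u/\la)\big)\le(1+\ve)\,\ell/\la.
\end{equation}
\end{cor}
\begin{proof}
By Lemma \ref{le:limit} it suffices to check each assertion, with room to
spare, for the functions \eqref{eq:laplace}. Along a convergent sequence we
have, at the base point,
$$
dt\to\int\xi\,d\nu,\qquad
\frac{\nab^2\phi}{\la^2\phi}\to\int\xi\otimes\xi\,d\nu.
$$
The first limit lies in the convex set $\{\xi_0\ge(1+|\xi'|^2)^{1/2}\}$. This
gives \eqref{eq:steep}.

Next, commuting $X$ through the equation,
$$
(\Box_g+\la^2)X\phi=2\nab^\alpha X^\beta\,\nab_\alpha\nab_\beta\phi
+\big(\Box_gX^\beta+R^\beta{}_\alpha X^\alpha\big)\nab_\beta\phi.
$$
By \eqref{eq:adm2} the last term is $O(\la w\phi)$, and the tensor
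$w^{-1}\nab X$ is bounded. By \eqref{eq:adm3} with $\rho=2R_1$ we have
$w^{-1}\nab^\alpha X^\beta\xi_\alpha\xi_\beta\ge c_\rho$ for all $\xi\in\cH$.
So \eqref{eq:sub} holds with $c_1=c_\rho$.

Finally, cover $\cH$ by finitely many sets, say $J$ of them, on each of which
$\xi\cdot u\le1+\ve/2$ for some future directed unit vector $u$ with
$|u|\le2R_1$. One of these sets has $\nu$-measure at least $1/J$. For the
corresponding $u$, and for $\ell>2\ve^{-1}\log J$,
$$
\Phi(-\ell u)\ge J^{-1}e^{-(1+\ve/2)\ell}>e^{-(1+\ve)\ell}.
$$
This gives \eqref{eq:step}.
\end{proof}

\subsection{The gradient estimate}
\begin{lemma}\label{le:gradient}
For large $\la$ we have $Xt(p)<R$ at every good point $p$ with
$s(p)\ge2\delta$.
\end{lemma}
\begin{proof}
Let $\psi=R\la\phi-X\phi=\la\phi\,(R-Xt)$. Then $\psi\ge0$ on $W_p$. By
\eqref{eq:sub},
\begin{equation}\label{eq:super}
-\Box_g\psi=\la^2\psi+(\Box_g+\la^2)X\phi\ge c_1\la^2w\,\phi
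\qquad\text{on }W_p\cap\{s\ge\delta\}.
\end{equation}

We first choose a cone on which to use normal coordinates. Fix $S_1$ large and
then $r_0$ small, both independent of $\la$. Set $r=r_0$ if $s(p)\le S_1$, and
$r=\log(2+s(p))$ otherwise. For a finite slab only the first case is needed.
We pull $g$ back by $\exp_p$ to $\{z\in\cC:\,z^0\ge-r\}$, and claim that on
this set $s\ge\delta$ and $s(p)-s\gtrsim|z|$, that the coordinate norms are
equivalent to $|\cdot|$, that the Christoffel symbols are bounded, and that
\begin{equation}\label{eq:normal}
|g^{\alpha\beta}-m^{\alpha\beta}|\les w(p)\,|z|^2e^{C|z|},\qquad
|\Gamma^\mu_{\alpha\beta}|\les w(p)\,|z|\,e^{C|z|}.
\end{equation}

To see this, transport the frame in parallel along the radial geodesics. If
$s(p)\le S_1$ the frame stays bounded because $r_0$ is small. If $s(p)>S_1$,
then as long as the frame is bounded the components of $X$ in it change by
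$O\big(r(1+s(p))^{-\gamma}\big)$, which is small. Since $X$ is bounded and
uniformly time-like, a continuity argument shows that the frame stays bounded
in this case too. In both cases $r^2|\Rm|+r^3|\nab\Rm|$ is small. In addition,
$|\nab w|\les w$ gives $|\Rm|+|\nab\Rm|\les w(p)e^{C|z|}$. The claim follows by
integrating the Jacobi equation and its first derivative along the radial
geodesics.

By \eqref{eq:growth} and \eqref{eq:deriv}, on this cone
\begin{equation}\label{eq:psibound}
|\pa^k\psi|\les\la^{k+1}\phi(p)\,e^{-c\la|z|},\qquad k\le2.
\end{equation}
Let $\chi=\chi_0(z^0/r)$, where $0\le\chi_0\le1$ is a fixed smooth function,
equal to $1$ on $[-1/2,0]$ and to $0$ on $(-\infty,-1]$. Kirchhoff's formula
\eqref{eq:kirchhoff}, applied to $\chi\psi$, gives
\begin{equation}\label{eq:three}
\psi(p)=\int\chi\,(-\Box_g\psi)\,d\mu+\int\chi\,(\Box_g-\Box_m)\psi\,d\mu
-\int[\Box_m,\chi]\psi\,d\mu.
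\end{equation}

The first integrand is positive by \eqref{eq:super}. The set $|z'|\le\la^{-1}$
has $\mu$-measure $\la^{-2}/2$, and on it $w\phi\gtrsim w(p)\phi(p)$. So the
first integral is at least $c\,w(p)\phi(p)$.

By \eqref{eq:normal} and \eqref{eq:psibound}, the absolute value of the second
integral is at most
$$
Cw(p)\phi(p)\int_0^\infty\big(\la^3\rho^2+\la^2\rho\big)
e^{(C-c\la)\rho}\,\rho\,d\rho\les\la^{-1}w(p)\phi(p).
$$

The absolute value of the third integral is at most
$$
C\la^2\phi(p)\int_{r/2}^\infty e^{-c\la\rho}\,\rho\,d\rho
\les\phi(p)\,e^{-c\la r/4}.
$$
Since $r\gtrsim\log(2+s(p))$ and $w\gtrsim(1+s)^{-2}$, this is also
$O\big(\la^{-1}w(p)\phi(p)\big)$ for large $\la$. Altogether
$\psi(p)\ge(c-C\la^{-1})\,w(p)\phi(p)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:time}}
Let $Z$ be the complement of the open set on which all inequalities in
\eqref{eq:boot} hold strictly. Suppose that $Z$ contains a point $p_1$, and
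choose a point $p$ of the compact set $Z\cap W_{p_1}$ at which $s$ is
smallest. By Lemma \ref{le:collar}, $s(p)>2\delta$.

All other points of $W_p$ have smaller $s$, and so do not belong to $Z$. Hence
$\phi$ increases along future directed causal curves in $W_p$, and
$\phi(p)\ge1$. By continuity the remaining inequalities in \eqref{eq:boot}
hold at $p$. Here $Xt(p)\ne0$ because $X$ and $\nab t$ are both time-like.
Thus $p$ is good. Now \eqref{eq:steep}, with $\ve<1-\beta^2$, and Lemma
\ref{le:gradient} show that $p\notin Z$. This contradiction proves that every
point is good, and \eqref{eq:temporal} follows. If $a=1$, the last assertion
of the theorem follows from \eqref{eq:steep} and Lemma \ref{le:collar}.

It remains to compare $t$ with $\tau$ at a point $p$ with $s(p)\ge\delta$. Let
$p_*$ be the point where a maximizing geodesic from $\Si$ to $p$ crosses
$\{s=\delta\}$. By \eqref{eq:steep} and the reverse Cauchy--Schwarz inequality,
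$$
t(p)-t(p_*)\ge(1-\ve)^{1/2}\big(\tau(p)-\tau(p_*)\big).
$$
For the opposite bound we start at $p$ and apply \eqref{eq:step} repeatedly.
Each step lowers $s$ by an amount comparable to $\ell/\la$, so we reach a point
$p_{**}$ with $s(p_{**})<\delta$. The broken time-like geodesic from $p_{**}$
to $p$ has length at most $\tau(p)-\tau(p_{**})$. Hence
$$
t(p)-t(p_{**})\le(1+\ve)\big(\tau(p)-\tau(p_{**})\big).
$$
At $p_*$ and $p_{**}$ we have $t=\tau+O(\la^{-1})$ by Lemma \ref{le:collar}.
Since $\ve$ is arbitrary, the theorem is proved. \qed

\section{The spatial coordinates}
We now fix $\la$, and the constants may depend on it. On a finite regular slab
the linear energy estimates show that $\phi\in C_b^\infty$. Since $\phi\ge1$,
the function $t$ of Theorem \ref{th:time} is in $C_b^\infty$ as well.

\begin{prop}\label{pr:space}
Let $W$ be a finite regular slab. Let $t\in C_b^\infty(W)$ satisfy
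\eqref{eq:temporal}, with $t=0$ on $\Si$ and $t>T$ on the top. For every
sufficiently large constant $\ka$ the solution $x$ of \eqref{eq:space},
\eqref{eq:gendata} exists on $\{t\le T\}$. The map $(t,x)$ is a diffeomorphism
of this set onto $[0,T]\times\Si$, and the image is a regular slab.
\end{prop}
\begin{proof}
The flow of $\nab t/g(\nab t,\nab t)$ identifies $\{t\le T\}$ with
$[0,T]\times\Si$. In the resulting coordinates $(t,y)$ we have
$g=-N^2dt^2+g_t$, where $N$, $g_t$ and their inverses are in $C_b^\infty$.
Since $dx(\nab t)=-N^{-2}\pa_tx$, multiplication of \eqref{eq:space} by $-N^2$
turns the damping term into $\ka\,\pa_tx$.

We look for $x$ in the form $x(t,y)=\exp_yv(t,y)$, where $v$ is a small vector
field and $\exp$ refers to $\gh$. Then $\pa_tx=(d\exp_y)_v\,\pa_tv$. Applying
the inverse of $(d\exp_y)_v$ to the equation we obtain
$$
\pa_t^2v+\ka\,\pa_tv-N^2g_t^{ij}D_iD_jv=G(t,y,v,\pa v),\qquad
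v|_{t=0}=0,\quad\pa_tv|_{t=0}=V/a.
$$
Here $G$ does not depend on $\ka$. It is a polynomial of degree two in $\pa v$,
with coefficients in $C_b^\infty$ for small $|v|$.

The field $v_0=\ka^{-1}(1-e^{-\ka t})V/a$ has the same data and is annihilated
by $\pa_t^2+\ka\pa_t$. The spatial derivatives of $\ka v_0$ and of $\pa_tv_0$
are bounded uniformly in $\ka$. So Lemma \ref{le:damped} applies to $v-v_0$.
It gives a solution $v\in C_b^\infty$ with $|v|+|D_iv|\le C\ka^{-1/2}$.

For large $\ka$ each map $x(t,\cdot)$ is thus uniformly $C^1$-close to the
identity. It is a local diffeomorphism, and it is injective on balls of a
fixed radius. Since it moves points by much less than this radius, it is
injective and proper. Hence it is a diffeomorphism of $\Si$. Its derivatives
and those of its inverse are bounded, so the image slab is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:compact}]
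Choose a compact set $K'\subset M^+$ which is a neighborhood of
$J^-(K)\cap M^+$ in $M^+$, and let $Q=J^-(K')\cap M^+$. This set is compact. We
embed it in a regular slab, using two known results. By Bernal and S\'anchez
\cite{B-S}, a globally hyperbolic space-time with a smooth space-like Cauchy
hypersurface $\Si$ can be written as $\R\times\Si$, with $\Si=\{s=0\}$ and
$g=-\alpha^2ds^2+g_s$. By \cite{M-N}, every manifold carries a complete metric
of bounded geometry.

Modifying such a metric on a compact set, we obtain a metric $\gh'$ of bounded
geometry which equals $\gh$ near $Q\cap\Si$. Let $0\le\chi\le1$ be smooth,
compactly supported and equal to $1$ near $Q$. Set
$$
g'=\chi\,g+(1-\chi)(-ds^2+\gh').
$$
With this metric each $[0,S]\times\Si$ is a regular slab. The metrics agree
near $Q$, and $Q$ is closed and contains the past in $M^+$ of each of its
points. So the past directed causal curves issuing from $Q$ are the same for
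$g$ and $g'$, and $\tau$ is unchanged on $Q$.

Choose $T>\max_Q\tau+1$, and then $S$ so large that $\tau>T+1$ on the top.
Lemma \ref{le:finite} and Theorem \ref{th:time}, with $a=1$, give the function
$t$ and the estimates \eqref{eq:mainest}. Proposition \ref{pr:space}, with
$V=0$, gives $x$. For $p\in Q$ the point $y(p)$ lies in $Q\cap\Si$. Hence for
large $\ka$ the point $x(p)$ lies in the region where $\gh'=\gh$. So $(t,x)$
solves the original gauge equations on the interior of $Q$, and Lemma
\ref{le:reduce} completes the proof.
\end{proof}

\section{Global existence for complete space-times}
We need two further lemmas. The first produces regular slabs inside $M^+$, and
the second allows us to change the damping smoothly.

\begin{lemma}\label{le:slab}
Under the hypotheses of part 1) of Theorem \ref{th:complete}, $M^+$ contains a
finite regular slab with base $\Si$ on whose top $\inf\tau>T$.
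\end{lemma}
\begin{proof}
Far out in an end, the data on a Euclidean ball of radius $10(T'+1)$ are close
to flat data in every $C^k$. We use Cauchy stability and finite speed of
propagation, see \cite[Chapter 7]{H-E}. They show that Gaussian coordinates
exist up to time $T'$ over the complement of a compact set $\Si_0$, and that
in them the metric tends to the Minkowski metric, with all derivatives, at
infinity. After enlarging $\Si_0$, the past of each point of this region is
covered by Gaussian coordinates. So the Gaussian time there equals $\tau$. If
$\Si$ is closed we take $\Si_0=\Si$.

The normal geodesics of length $T'$ issuing from $\Si_0$ fill a compact set
$Q_0$. Every point with $\tau<T'$ lies on a maximizing normal geodesic, and
hence lies in $Q_0$ or in the Gaussian region. Let $0\le\chi\le1$ be smooth,
compactly supported and equal to $1$ near $Q_0$. Let $t$ be given by Theorem
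\ref{th:compact} with $K=M^+\cap\operatorname{supp}\chi$. On $\{\tau<T'\}$ the
function $s=\chi t+(1-\chi)\tau$ is smooth, and
$$
ds=\chi\,dt+(1-\chi)\,d\tau+(t-\tau)\,d\chi.
$$
The sum of the first two terms is time-like, uniformly in $\la$, and the third
term tends to zero as $\la\to\infty$. We fix $\la$ so that $ds$ is time-like
and $|s-\tau|<(T'-T)/4$. Outside a compact set $s=\tau$. Hence the flow of
$\nab s/g(\nab s,\nab s)$ identifies $\{s\le(T+T')/2\}$ with a regular slab,
and on its top $\tau\ge T+(T'-T)/4$.
\end{proof}

\begin{lemma}\label{le:switch}
Suppose that the solution of \eqref{eq:time}, \eqref{eq:space},
\eqref{eq:gendata} with constant coefficients $\la_1,\ka_1$ identifies a region
of space-time with a regular slab $[0,2]\times\Si$. Let $\la(t)\in[0,\la_1]$
and $\ka(t)\in[0,\ka_1]$ be smooth functions, equal to $\la_1$ and $\ka_1$ for
$t\ge\eta$. If $\eta$ is small, then the solution with these coefficients and
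the same data identifies a subregion with a regular slab $[0,1]\times\Si$. The
two coordinate systems differ by $O(\eta)$ in $C^1$.
\end{lemma}
\begin{proof}
We use the first coordinate system to regard $g$ as a metric on
$[0,2]\times\Si$, and extend it slightly to $t<0$. We look for the inverse
$\Theta$ of the second coordinate system. Let $G=\Theta^*g$. Since $\Theta$ is
a local isometry from $G$ to $g$, its tension field vanishes. The gauge
condition $\Gamma=F$ for $G$ is therefore equivalent to
$$
G^{\alpha\beta}\Big(\pa_\alpha\pa_\beta\Theta^\sigma
-\hat\Gamma^\mu_{\alpha\beta}\pa_\mu\Theta^\sigma
+\Gamma^\sigma_{\mu\nu}(\Theta)\,\pa_\alpha\Theta^\mu\pa_\beta\Theta^\nu\Big)
=F^\mu(t,G)\,\pa_\mu\Theta^\sigma,
$$
where $\Gamma^\sigma_{\mu\nu}$ are the Christoffel symbols of $g$.

We write $\Theta(t,x)=(t+\zeta^0,\exp_x\zeta')$ and obtain a quasilinear wave
system for $\zeta=(\zeta^0,\zeta')$, with scalar principal part and zero data.
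The functions $\la(t)$ and $\ka(t)$ enter it undifferentiated, and only in
lower order terms. The function $\zeta=0$ solves the system up to an error
which is supported in $0\le t\le\eta$. This error is bounded with all spatial
derivatives, uniformly in $\eta$.

The standard energy estimates in uniformly local Sobolev spaces \cite{Ka} use
only spatial derivatives of the equation. For small $\eta$ they give a
solution $\zeta\in C_b^\infty([0,1]\times\Si)$ with
$|\zeta|+|\pa\zeta|\le C\eta$. As in Proposition \ref{pr:space}, $\Theta$ is
then a diffeomorphism onto its image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:complete}]
For part 1) we take the slab of Lemma \ref{le:slab}. By Theorem \ref{th:time}
we have $t>T$ on its top for large $\la$. Proposition \ref{pr:space} and Lemma
\ref{le:reduce} give the solution. A future inextendible causal curve that
starts on the base of a regular slab crosses all of its slices. So the level
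sets of $t$ are Cauchy hypersurfaces of $M$.

For part 2) we construct the coordinates on $[j,j+1]\times\Si$ by induction on
$j\ge0$. Suppose that they have been constructed up to the Cauchy hypersurface
$\Si_j=\{t=j\}$, which we identify with $\Si$ by means of $x$. If there are
ends, suppose also that the data induced on $\Si_j$ are asymptotically
Euclidean, and that $a-1$ and $V$ tend to zero at infinity with all
derivatives. Let $\tau_j$ be the Lorentzian distance from $\Si_j$.

By completeness and Lemma \ref{le:slab} there is a regular slab with base
$\Si_j$ on whose top $\tau_j>3$. Theorem \ref{th:time} and Proposition
\ref{pr:space} give constants $\la_j$ and $\ka_j$ for which the coordinates
continue to $[j,j+2]\times\Si$, with $|t-j-\tau_j|$ as small as we please. If
$j\ge1$ we take $\la_j\ge\la_{j-1}$ and $\ka_j\ge\ka_{j-1}$. We then let
$\la(t)$ and $\ka(t)$ increase smoothly from the old values to the new ones on
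a short interval $[j+\eta/2,\,j+\eta]$. By Lemma \ref{le:switch} we obtain
coordinates on $[j,j+1]\times\Si$ such that
\begin{equation}\label{eq:tauj}
|t-j-\tau_j|\le2^{-j-1}\ve.
\end{equation}
They join the previous coordinates smoothly, because near $\Si_j$ they solve
the same equations with the same Cauchy data.

To recover the hypothesis at infinity, consider translates by a sequence of
points that diverges in an end. In Gaussian coordinates the translated metrics
converge to $m$. The translated solutions of the gauge equations are locally
bounded with all derivatives. Each of their limits solves the gauge equations
in Minkowski space with the data \eqref{eq:gaugedata}. By uniqueness it is the
standard coordinate system, which is a solution for all $\la$ and $\ka$. So the
hypothesis holds on $\Si_{j+1}$, and the induction continues.

In the future of $\Si_j$ we have $|\tau-j-\tau_j|\le\sup_{\Si_j}|\tau-j|$.
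Together with \eqref{eq:tauj} this gives $|t-\tau|\le\ve$. A point of $M^+$ not
covered by the coordinates would lie in the future of every $\Si_j$, and there
$\tau$ would be infinite. So all of $M^+$ is covered, and Lemma
\ref{le:reduce} completes the proof.
\end{proof}

\section{Dispersive space-times}
To prove Theorem \ref{th:disp} we construct a vector field $X$ for all time.
The weight in $q$ used below is of the kind that appears in the energy
estimates of Alinhac \cite{A} and of \cite{L-R1}.

\begin{lemma}\label{le:disp}
Under the hypotheses of Theorem \ref{th:disp} the slab $M^+$ is admissible.
\end{lemma}
\begin{proof}
Write $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$ and
$\tilde q=\langle y\rangle-s$, and set
$$
w_1=(1+s)^{-\gamma}\langle\tilde q\rangle^{-1-2\gamma},\qquad
w_2=(1+s)^{-1-\gamma},\qquad w=w_1+w_2.
$$
By \eqref{eq:disp}, and since $\langle\tilde q\rangle\langle y\rangle\gtrsim1+s$,
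\begin{equation}\label{eq:ws}
\sum_{k=1}^3|\pa^kh|\les(w_1w_2)^{1/2}\le w,\qquad
w_1|h|_{\LT}+w_1\langle y\rangle^{-2}+|\pa h|_{\LT}\les w_2.
\end{equation}
Choose $S_2$ so that $|h|$ is small for $s\ge S_2-1$. Let $Y$ be a convex
combination of $n$ and $\pa_s$, with coefficients depending on $s$, which
equals $n$ for $s\le S_2-1$ and $\pa_s$ for $s\ge S_2$. We define
$$
X=e^{-f}Y,\qquad
f=-(1+s)^{-\gamma}\Big(B+A\int_{-\infty}^{\tilde q}
\langle\sigma\rangle^{-1-2\gamma}d\sigma\Big).
$$
For any positive constants $A$ and $B$ the function $f$ is bounded, and
\eqref{eq:adm1} and \eqref{eq:adm2} hold. It remains to verify \eqref{eq:adm3}.
By continuity we may assume that $y\ne0$.

Let $u$ be causal and normalized by $ds(u)=1$. Write $u=L+v$ and
$\theta=1-d|y|(u)$. Then $v$ is a spatial vector with radial component
$-\theta$, and $|v|^2=2\theta+m(u,u)$ in the Euclidean norm. Since
$m(u,u)\le-h(u,u)$,
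$$
|v|^2\le2\theta+C|h|_{\LT}+C|h|\big(|\theta|+|v|^2\big).
$$
Let $s\ge S_2$. Considering the two signs of $\theta$ separately, we find a
constant $C_1$ such that
$$
|\theta|+|v|^2\les\theta_*,\qquad\text{where}\quad
\theta_*=\theta+C_1|h|_{\LT}.
$$
Hence, by \eqref{eq:ws},
$$
|g(\nab_uY,u)|=\tfrac12|(\pa_sh)(u,u)|
\les|\pa h|_{\LT}+|\pa h|\big(|\theta|+|v|^2\big)\les w_1\theta_*+w_2.
$$
On the other hand $-d\tilde q(u)=\theta+O(\langle y\rangle^{-2})$, so that
$$
df(u)\ge Aw_1\theta_*+(\gamma B-CA)\,w_2.
$$
For $s\le S_2$ we simply have $df(u)\ge cB-CA$ and $|g(\nab_uY,u)|\les1$. Now
$$
g(\nab_uX,u)=e^{-f}\big(df(u)\,|g(Y,u)|+g(\nab_uY,u)\big).
$$
If we choose $A$ large and then $B$ large, the right hand side is
$\gtrsim w_1|\theta|+w_2$ everywhere.

Suppose finally that $u$ is a multiple of a unit time-like vector of norm at
most $\rho$. Then $2\theta\ge-m(u,u)\ge c\rho^{-2}-C|h|$. So $\theta$ is
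bounded below when $s$ is large in terms of $\rho$. For the remaining values
of $s$ the weights $w_2$ and $w$ are comparable. This proves \eqref{eq:adm3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disp}]
By Lemma \ref{le:disp} and Theorem \ref{th:time}, for every large constant
$\la$ the function $t$ exists on $M^+$ and satisfies \eqref{eq:temporal}. This
gives the bounds for the lapse and shows that $t$ is comparable to $s$. In
particular the level sets of $t$ are Cauchy hypersurfaces, and the flow of
$\nab t$ makes each region $\{j\le t\le j+3\}$ a finite regular slab.

We take $\gh$ Euclidean and construct $x$ on the regions $\{j\le t\le j+1\}$ one
after another. At each step we apply Proposition \ref{pr:space} and Lemma
\ref{le:switch} as in the previous section, but we raise only $\ka$. This does
not change $t$, since \eqref{eq:time} does not involve $\ka$. Lemma
\ref{le:reduce} completes the proof.
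\end{proof}

\section{Coordinate singularities for weak damping}
We conclude by showing that $\la_0$ must depend on the data. The example is an
explicit instance of the coordinate singularities observed in \cite{Al}.

\begin{prop}
For every $\la\ge0$ there is a Cauchy hypersurface of Minkowski space, equal to
a hyperplane outside a compact set, and a point $p$ in its future, such that
\eqref{eq:time}, \eqref{eq:gaugedata} has no solution with time-like gradient
on $J^-(p)\cap M^+$.
\end{prop}
\begin{proof}
Let $s$ and $r$ be the usual time and radial coordinates. Let $\Si$ be the
graph $s=\sigma(r)$, where $\sigma$ is smooth and supported in $(1/2,2)$, with
$|\sigma'|<1/2$, $\sigma'(1)=0$ and $\sigma''(1)=2$.

For $\la=0$ the solution $t_0$ is a radial free wave. Hence
$(\pa_s+\pa_r)(rt_0)$ is constant along incoming light rays, and on the axis it
equals $t_0$. On $\Si$ we have $t_0=0$ and
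$dt_0=(1-\sigma'^2)^{-1/2}(ds-\sigma'dr)$. Therefore
$$
t_0\big(r+\sigma(r),0\big)
=r\,\Big(\frac{1-\sigma'(r)}{1+\sigma'(r)}\Big)^{1/2}.
$$
The derivative of the right hand side at $r=1$ is $-1$. So $\pa_st_0<0$ at the
corresponding point $p$ of the axis.

Let $\phi$ solve \eqref{eq:phi} with $a=1$. As $\la\to0$ the function
$(\phi-1)/\la$ converges to $t_0$ in $C^1$ on compact sets. Thus
$\pa_s\phi(p)<0$ for small $\la>0$. A solution $t$ with time-like gradient
would satisfy $\pa_st>0$ and, by uniqueness, $e^{\la t}=\phi$. This is
impossible. Finally, dilating $\Si$ by a factor $\ell$ has the same effect as
replacing $\la$ by $\ell\la$. The result for any given $\la$ follows by taking
$\ell$ small.
\end{proof}

\end{document}
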